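\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Df}{\Delta_\infty}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\title[Dimension-free estimates for the $\infty$-Laplacian]{Dimension-free $C^{1,\alpha}$ estimates for equations involving the infinity-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an interior $C^{1,\al}$ estimate for infinity-harmonic functions in which neither the exponent nor the constant depends on the dimension. The estimate holds in every real Hilbert space, so absolutely minimizing Lipschitz extensions have locally H\"older continuous gradients there. We deduce a dimension-free $C^{1,\al}$ estimate for viscosity solutions of $\Df u=f(x,u)$ that requires only a bound on the right hand side. The proof uses no compactness. It rests on a quantitative Hopf-type lemma for the gap between a solution and its least semiconcave majorant.

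\medskip
\noindent{\bf Keywords.} Infinity Laplacian, gradient regularity, dimension-free estimates, absolutely minimizing Lipschitz extension, Hilbert space.

\medskip
\noindent{\bf 2020 Mathematics Subject Classification.} 35J70, 35B65, 35R15
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\Om\subseteq\R^N$, $N\ge2$, be a bounded domain, and let $f:\Om\times\R\to\R$ and $b:\partial\Om\to\R$ be continuous. Bhattacharya and Mohammed \cite{BM} found general conditions under which the problem
\begin{equation}\label{dp}
\left\{\begin{array}{rcll}
\Df u:=\langle D^2u\,Du,Du\rangle&=&f(x,u)&\mbox{in }\Om,\\[.1cm]
u&=&b&\mbox{on }\partial\Om
\end{array}\right.
\end{equation}
has a viscosity solution. They showed that solutions are locally Lipschitz continuous, and recalled that H\"older continuity of the gradient was open for $N\ge3$ even when $f\equiv0$. The present work concerns this question, and in particular the part played in it by the dimension.

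We first review what is known. Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ \cite{A} shows that nothing better than $C^{1,1/3}$ can be expected. In the plane, infinity-harmonic functions were shown to be $C^1$ by Savin \cite{S}, $C^{1,\al}$ by Evans and Savin \cite{ESa}, and recently $C^{1,1/3}$ by Xu \cite{X}; see also \cite{STU}. In higher dimensions Evans and Smart \cite{ESm} proved differentiability at every point, and Lindgren \cite{L} extended this to right hand sides of class $C^1$. The strongest result for $N\ge3$ is the recent theorem of OpenAI \cite{O}, which gives an interior $C^{1,\al_N}$ estimate for infinity-harmonic functions. There the exponent $\al_N>0$ comes from a compactness argument. It is not effective, and both it and the constant depend on $N$.

Neither the Lipschitz estimate nor the conjectured exponent $1/3$ depends on $N$, but \cite{O} leaves open the possibility that $\al_N\to0$. Our main result excludes this. We prove that there are \emph{absolute} constants $\al>0$ and $C$ such that
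\begin{equation}\label{main}
|Du(x)-Du(y)|\le C\,|x-y|^\al\,\osc_{B_1}u,\qquad x,y\in B_{1/2},
\end{equation}
for every bounded infinity-harmonic function in the unit ball of \emph{any real Hilbert space}, see Theorem \ref{T1}. Absolutely minimizing Lipschitz extensions exist in this generality \cite{PSSW}, but we know of no earlier result on their differentiability in infinite dimensions. We then show that all solutions of \eqref{dp} satisfy an estimate of the same kind, with absolute constants, see Theorem \ref{T2}. Our exponent can in principle be computed, but it is extremely small. We do not reach the exponent $1/3$, which remains open for $N\ge3$.

The proof owes its outline to \cite{O}. Three ideas come from there: to measure the failure of affineness by the gap between $u$ and a semiconcave envelope, to use the fact that this envelope is again a subsolution, and to follow an extremal gap down to small scales, where monotonicity of slopes forces flatness. The choice of an almost maximal scale in Theorem \ref{T1} is also modelled on \cite{O}, and thin tubes along the gradient go back to \cite{ESa}. In \cite{O} these ideas are carried out on a blow-up limit in a fixed dimension, at points of exact contact, and through further passages to the limit. We replace all of this by inequalities. The new ingredients are a Hopf-type lemma with an explicit gain (Lemma \ref{hopf}), and a small time lag in the envelope, which keeps track of the size of the gradient and allows a pigeonhole argument over finitely many scales (Lemma \ref{gain}). The only property of $u$ that we use is the convexity of its maximum over a ball as a function of the radius, and the same for $-u$.

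The paper is arranged as follows. Section 2 contains notation and three facts about sup- and inf-convolutions. In Section 3 we define flatness and study approximate slopes. Section 4 is devoted to the Hopf-type lemma, and in Section 5 we use it to show that the gap decays. The estimate \eqref{main} is proved in Section 6, and the inhomogeneous equation is treated in Section 7. Three auxiliary lemmas are proved in the Appendix.

\section{\bf Preliminaries}

Here we set up the notation and record the consequences of the equation that will be needed. Throughout, $X$ is a real Hilbert space with inner product $x\cdot y$ and origin $o$, $B_r(x)$ is an open ball, and $B_r=B_r(o)$. The letter $C$ denotes absolute constants, and $O(t)$ is a scalar or vector of norm at most $Ct$.

\medskip
\noindent{\bf Definition.} A function $u$ on an open set $\Om\subseteq X$ is \emph{infinity-harmonic} if, for every $x\in\Om$, both
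\[
r\mapsto\sup_{|y-x|\le r}u(y)\qquad\mbox{and}\qquad r\mapsto\sup_{|y-x|\le r}(-u(y))
\]
are finite and convex for $0\le r<\dist(x,X\setminus\Om)$.

\medskip
This property follows from comparison with cones, applied on annuli and punctured balls. In particular, viscosity solutions of $\Df u=0$ in $\R^N$ are infinity-harmonic in this sense \cite{CEG,ACJ}.

Let $w$ be $L$-Lipschitz on $X$. Put $w^0=w_0=w$ and, for $s>0$,
\[
w^s(x)=\sup_y\Big\{w(y)-\frac{|y-x|^2}{2s}\Big\},\qquad
w_s(x)=\inf_y\Big\{w(y)+\frac{|y-x|^2}{2s}\Big\}.
\]
Only points with $|y-x|\le2Ls$ matter. Both functions are $L$-Lipschitz and lie within $sL^2/2$ of $w$. Moreover $(w^s)^t=w^{s+t}$, $(w_s)_t=w_{s+t}$ and $(w_s)^s\le w\le(w^s)_s$. We write
\[
\ell(x)=\limsup_{z,z'\to x}\frac{|u(z')-u(z)|}{|z'-z|}
\]
for the local Lipschitz constant of $u$. If $\ell\le l$ on a convex set, then $u$ is $l$-Lipschitz on that set. The following lemma is well known, see \cite{CEG,ACJS}.

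\begin{lem}\label{conv}
Let $u$ be $L$-Lipschitz on $X$ and infinity-harmonic in $B_\rho(x)$. For $0\le s<\rho/(2L)$, the function $s\mapsto u^s(x)$ is convex, $s\mapsto u_s(x)$ is concave, and
\[
u^s(x)-u(x)\ge\tfrac12s\,\ell(x)^2,\qquad u(x)-u_s(x)\ge\tfrac12s\,\ell(x)^2.
\]
\end{lem}

\begin{proof}
Let $M(x,r)=\sup_{|y-x|\le r}u(y)$. Then $u^s(x)=\sup_{0\le v\le2L}\{M(x,sv)-sv^2/2\}$ is a supremum of convex functions of $s$. If $z\ne z'$ are close to $x$ and $u(z')-u(z)\ge l|z'-z|$, convexity gives $M(z,r)\ge u(z)+lr$ for $|z'-z|\le r\le\rho/2$. Letting $z,z'\to x$ we get $M(x,r)\ge u(x)+r\ell(x)$, and we take $r=s\ell(x)$. The statements on $u_s$ follow by considering $-u$.
\end{proof}

We call $g$ \emph{$s$-semiconcave} if $g-|\cdot|^2/(2s)$ is concave. If $g$ is also $L$-Lipschitz, then at each $x$ it has a \emph{supergradient} $q$, with $|q|\le L$:
\begin{equation}\label{sg}
g(x+h)\le g(x)+q\cdot h+\frac{|h|^2}{2s},\qquad h\in X.
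\end{equation}
Following Lasry and Lions \cite{LL}, set
\[
\W_sw=(w^s)_s .
\]
This is the infimum of all paraboloids $c+|\cdot-z|^2/(2s)$ lying above $w$. It is $L$-Lipschitz, $s$-semiconcave and nondecreasing in $s$. The next lemma is a discrete form of the subsolution property of the envelope in \cite{O}. Its starting point is the observation of Armstrong and Smart \cite{AS} that sup-convolutions are subsolutions of a difference equation.

\begin{lem}\label{sub}
Let $0<\dl<s$ and $\kappa\ge0$. Let $u$ be $L$-Lipschitz on $X$ and infinity-harmonic in $B_{10L(s+\kappa)}(x)$, and put $w=u^{\kappa+\dl}$. Then
\[
2\W_sw(x)\le(\W_{s+\dl}w)^\dl(x)+(\W_{s-\dl}w)_\dl(x).
\]
\end{lem}

\begin{proof}
The function $(\W_{s-\dl}w)_\dl=(w^{s-\dl})_s$ is $s$-semiconcave. So is $(\W_{s+\dl}w)^\dl$. Indeed, the quadratic form
\[
\frac{|y|^2}{2(s+\dl)}-\frac{|y-z|^2}{2\dl}-\frac{|z|^2}{2s}
\]
is nonpositive, hence concave. Therefore $\W_{s+\dl}w(y)-|y-z|^2/(2\dl)-|z|^2/(2s)$ is concave in $(y,z)$, and its supremum over $y$ is concave in $z$.

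Let $g$ be the mean of these two functions. By Lemma \ref{conv}, in $B_{4Ls}(x)$ we have
\[
2g\ge w^\dl+w_\dl\ge u^{\kappa+2\dl}+u^\kappa\ge2w .
\]
Thus the paraboloid on the right of \eqref{sg} lies above $w(x+h)$ when $|h|<4Ls$. When $|h|\ge4Ls$ it is at least $w(x)+L|h|\ge w(x+h)$. Hence $\W_sw(x)\le g(x)$.
\end{proof}

\begin{lem}\label{super}
Let $0<\dl\le\ep/2$. Let $u$ be $L$-Lipschitz on $X$ and infinity-harmonic in $B_{5L\ep}(x)$. Then for every $\zeta\in X$,
\[
(u_\ep)^\dl(x+\zeta)+(u_\ep)_\dl(x-\zeta)\le2u_\ep(x)+2|\zeta|^2/\ep .
\]
\end{lem}

\begin{proof}
Put $v=u_\dl$ and $\ep'=\ep-\dl$, so that $u_\ep=v_{\ep'}$. Let $|z-x|\le2L\ep$. For all $k$ we have $u_\ep(x\pm\zeta+k)\le v(z+k)+|x\pm\zeta-z|^2/(2\ep')$. Hence the left side is at most
\[
v^\dl(z)+v_\dl(z)+\big(|x-z|^2+|\zeta|^2\big)/\ep' .
\]
By Lemma \ref{conv}, $v^\dl(z)+v_\dl(z)\le u(z)+u_{2\dl}(z)\le2v(z)$. Now take the infimum over $z$.
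\end{proof}

\section{\bf Flatness and Approximate Slopes}

In this section we introduce the quantity whose decay will give \eqref{main}, and study functions for which it is bounded over a long range of scales.

Let $u$ be Lipschitz on $X$. The \emph{flatness} $\lm(x,s)$ is the infimum of all $\lm\ge0$ for which there is a vector $p$ with
\begin{equation}\label{fit}
|u(x+tp+h)-u(x)-p\cdot(tp+h)|\le\lm s+\frac{|h|^2}{s}\qquad\mbox{for all }|t|\le s,\ h\in X.
\end{equation}
Thus $u$ is nearly affine on a tube of length about $s|p|$ and radius $\sqrt\lm\,s$.

For $\Lm,L\ge1$, we say that $(x,s)$ is \emph{in the range $\Lm$} if $|x|\le\Lm L$ and $1/\Lm\le s\le\Lm$. We write $u\in\Z(\Lm)$ if, for some $L\ge1$, the function $u$ is $L$-Lipschitz on $X$, is infinity-harmonic in $B_{\Lm L}$, and has $\lm(x,s)<1$ for all $(x,s)$ in the range $\Lm$. For each such pair we fix a vector $p(x,s)$ satisfying \eqref{fit} with $\lm=1$, and we set
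\[
E(x,s)=\tfrac12|p(x,s)|^2,\qquad F(x,s)=\W_su(x)-u(x)\ge0 .
\]
We call $F$ the \emph{gap}. Taking $t=0$ and $|h|=s$ in \eqref{fit} gives $|p(x,s)|\le3L$. The class $\Z(\Lm)$ is preserved by $u\mapsto-u$. If $u\in\Z(2\Lm\Lm')$ and $(x_0,s_0)$ is in the range $\Lm'$, then
\begin{equation}\label{resc}
u(x_0+s_0\,\cdot)/s_0\in\Z(\Lm),
\end{equation}
and $p$, $E$, $\ell$ and $F/s$ are unchanged at corresponding points and scales.

\medskip
\noindent{\bf Convention.} It is essential that no constant depends on $L$ or on $X$. From here to the end of Lemma \ref{flat}, $u\in\Z(\Lm)$. Every point used in a proof is reached from the given one by a controlled number of displacements $tp+h$, where $|p|\le CL$ and $|t|,|h|$ are bounded in terms of the parameters of the statement. So each statement involves only a range that depends on those parameters alone. We always take $\Lm$ so large that the vectors $p(x,s)$ and the lemmas of Section 2 are available there.

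\medskip
The first lemma is proved in the Appendix. Note that it controls $E$, and not only $p$, independently of $L$.

\begin{lem}\label{geo}
Let $\rho\ge2$, let $x'=x+t\,p(x,s)+h$ with $|t|,|h|\le\rho s$, and let $s/\rho\le s'\le\rho s$. Then
\[
|p(x',s')-p(x,s)|+|E(x',s')-E(x,s)|\le C\log\rho .
\]
\end{lem}

\begin{lem}\label{hl}
Let $p=p(x,S)$, $0\le\tau\le S/8$, $|t|\le S/2$ and $k\in X$. Then
\begin{equation}\label{form}
\big|u^\tau(x+tp+k)-u(x)-p\cdot(tp+k)-\tau|p|^2/2\big|\le S+2|k|^2/S .
\end{equation}
The supremum defining $u^s(x)$ may be restricted to points $x+s\,p(x,s)+O(s)$, and the infimum defining $u_s(x)$ to points $x-s\,p(x,s)+O(s)$. Moreover,
\begin{equation}\label{mono}
\tfrac12\ell(x)^2\le E(x,s)+C,\qquad E(x,s)\le E(x,s')+C\quad\mbox{for }s\le s'.
\end{equation}
\end{lem}

\begin{proof}
For $\tau=0$, \eqref{form} is \eqref{fit}. Let $\tau>0$, and write the competitor in $u^\tau(x+tp+k)$ as $x+(t+\tau)p+k+j$. By \eqref{fit}, its value differs from
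\[
u(x)+p\cdot(tp+k)+\tau|p|^2/2-|j|^2/(2\tau)
\]
by at most $S+2|k|^2/S+|j|^2/(4\tau)$. This gives \eqref{form}. When $k=o$ it also shows that any $j$ with $|j|>S$ does worse than $j=o$. Taking $t=0$, $\tau=s$, $S=8s$ and using Lemma \ref{geo}, we obtain the claim on the supremum, and by symmetry the claim on the infimum. We also obtain $(u^s(x)-u(x))/s=E(x,s)+O(1)$, so \eqref{mono} follows from Lemma \ref{conv}.
\end{proof}

The next lemma describes the effect on the envelope of replacing $u$ by $u^\kappa$. This is the time lag mentioned in the Introduction.

\begin{lem}\label{lag}
Let $0\le\kappa\le s$. Then
\begin{enumerate}[(i)]
\item $F(x,s)\le32s$;
\item $|\W_s(u^\kappa)(x)-\W_su(x)-\kappa E(x,s)|\le C\kappa$;
\item every supergradient of $\W_s(u^\kappa)$ at $x$ equals $p(x,s)+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $S=32s$ and $p=p(x,S)$. We have
\[
\W_s(u^\kappa)(x)=\inf_k\Big\{u^{s+\kappa}(x-sp+k)+\frac{|sp-k|^2}{2s}\Big\}.
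\]
By \eqref{form}, the expression in braces differs from $u(x)+\kappa|p|^2/2+|k|^2/(2s)$ by at most $S+|k|^2/(16s)$. This proves (i), and shows that the infimum may be restricted to $|k|\le13s$ for every $\kappa\in[0,s]$. For such $k$, the function $\tau\mapsto u^\tau(x-sp+k)-\tau|p|^2/2$ is convex, and by \eqref{form} its oscillation on $[0,4s]$ is at most $Cs$. It is therefore $C$-Lipschitz on $[s,2s]$. Together with Lemma \ref{geo}, this proves (ii).

By (i), (ii), Lemma \ref{geo} and \eqref{fit},
\[
\W_s(u^\kappa)(x+h)=\W_s(u^\kappa)(x)+p(x,s)\cdot h+O(s)\qquad\mbox{for }|h|\le s.
\]
Comparison with \eqref{sg} gives (iii).
\end{proof}

\section{\bf A Hopf-type Lemma}

Lemmas \ref{sub} and \ref{super} suggest that the supremum of the gap over all points is a convex function of the scale. We now prove a localized, quantitative version of this. It says that a gain on either end of a tube produces a definite gain at its centre.

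\begin{lem}\label{hopf}
There is an absolute constant $C_0\ge3$ with the following property. Let $s_1\le1/2$ be a power of $2$, let $R=C_0\log(1/s_1)$ and $p=p(o,1)$, and put
\[
Q=\big\{((s-1)p+h,\,s):\ s_1\le s\le2,\ |h|\le R+2\big\}.
\]
Let $0\le\kappa\le s_1/2$, $0<g\le1$ and $A,m\in\R$, and set
\[
G(x,s)=\W_s(u^\kappa)(x)-u(x)-As .
\]
Suppose that $G\le m$ in $Q$, and that $G\le m-g$ on one of the two ends $Q\cap\{s=s_1\}$, $Q\cap\{s=2\}$. Then $G(o,1)\le m-g/32$.
\end{lem}

\begin{proof}
Let $\dl\le s_1/2$ be a power of $2$ that will tend to zero; how small it must be may depend on $L$. Put $W(\cdot,s)=\W_s(u^{\kappa+\dl})$. By Lemmas \ref{geo} and \ref{lag}(iii), there is $K=C\log((R+2)/s_1)\ge1$ such that $W(x,s)-p\cdot x$ is $K$-Lipschitz on each slice of $Q$, and $|p(x,1)-p|\le K$ for $(x,s)\in Q$. We fix $C_0$ so large that $R\ge32K$, and put
\[
\beta=g/R^2,\qquad\ep=64\beta\le\frac{g}{16K^2}.
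\]
We divide the argument into three steps.

(i) \emph{Relaxing $u$.} Let
\[
V(x)=\inf_z\Big\{u(z)+p\cdot(x-z)+\frac{|x-z|^2}{2\ep}\Big\}=u_\ep(x+\ep p)-\frac\ep2|p|^2 .
\]
Clearly $V\le u$. Let $x=(s-1)p+h$ with $s_1\le s\le2$ and $|h|\le R+1$. If $d=|z-x|\ge1$, then by \eqref{fit} the expression in braces is at least $u(x)-Kd-1-d^2+8Kd^2>u(x)$. So only points with $|z-x|\le1$ matter. Since $\ep K^2/2\le g/32$, the Lipschitz bound for $W$ gives
\begin{equation}\label{relax}
W(x,s)-V(x)-As\le\sup_{|z-x|\le1}G(z,s)+\frac g{32}+\frac{\dl L^2}2 .
\end{equation}

We pass to the moving frame. With $x=(s-1)p+h$, put
\[
\vp(h,s)=W(x,s)-p\cdot x,\qquad\psi(h,s)=V(x)-p\cdot x,
\]
and write $\vp_\pm=\vp(\cdot,s\pm\dl)$ and $\psi_\pm=\psi(\cdot,s\pm\dl)$. Expanding the squares shows that
\[
V^\dl(x)=p\cdot x+\tfrac\dl2|p|^2+(\psi_+)^\dl(h),\qquad
V_\dl(x)=p\cdot x-\tfrac\dl2|p|^2+(\psi_-)_\dl(h),
\]
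and similarly for $W(\cdot,s\pm\dl)$. For $\dl\le\ep/2$, Lemmas \ref{sub} and \ref{super} therefore become
\begin{gather}
2\vp(h,s)\le(\vp_+)^\dl(h)+(\vp_-)_\dl(h),\label{a}\\
(\psi_+)^\dl(h+\zeta)+(\psi_-)_\dl(h-\zeta)\le2\psi(h,s)+2|\zeta|^2/\ep .\label{b}
\end{gather}

(ii) \emph{The barrier.} Let $s_*\in\{s_1,2\}$ be the end opposite to the one on which $G\le m-g$. Define
\[
\Psi(h,s)=As-\frac g4(s-s_*)^2+\beta|h|^2,
\]
and let $\mu$ be the supremum of $\vp-\psi-\Psi$ over $|h|\le R+1$ and $s\in[s_1,2]\cap\dl\mathbb Z$. We claim that, for small $\dl$,
\begin{equation}\label{claim}
\mu\le m+g/32+\dl L^2 .
\end{equation}
This proves the lemma. Indeed, $|1-s_*|\ge1/2$, and so
\[
G(o,1)\le\vp(o,1)-\psi(o,1)-A\le\mu-g/16 .
\]

(iii) \emph{Proof of \eqref{claim}.} We have $As-\Psi\le g$ everywhere, and $As-\Psi\le0$ if $s=s_*$ or $|h|\ge R$. By \eqref{relax}, it follows that $\vp-\psi-\Psi\le m+g/32+\dl L^2/2$ on both ends and for $|h|\ge R$. If \eqref{claim} fails, we can thus find $(h,s)$ with $|h|<R$ and $s_1<s<2$ such that
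\begin{equation}\label{near}
\vp(h,s)\ge\psi(h,s)+\Psi(h,s)+\mu-\dl^3 .
\end{equation}
Put $\xi=2\beta h$. By the definition of $\mu$, for $|k|\le1$,
\begin{equation}\label{touch}
\vp_\pm(h+k)-\beta|k|^2\le\psi_\pm(h+k)+\xi\cdot k+\Psi(h,s\pm\dl)+\mu .
\end{equation}
All the functions involved are globally Lipschitz. So for small $\dl$ only $|k|\le1$ matters in the convolutions below, and there $\vp_\pm(h+\cdot)$ is $K$-Lipschitz.

In $(\vp_+)^\dl(h)$ only $|k|\le2K\dl$ matters. Subtracting $|k|^2/(2\dl)$ from \eqref{touch} and taking suprema, we get
\[
(\vp_+)^\dl(h)-4\beta K^2\dl^2\le(\psi_+)^\dl(h+\dl\xi)+\tfrac\dl2|\xi|^2+\Psi(h,s+\dl)+\mu .
\]
Next, if $4K\dl<|k|\le1$ and $\beta\le1/(4\dl)$, then
\[
\vp_-(h+k)-\beta|k|^2+|k|^2/(2\dl)\ge\vp_-(h)\ge(\vp_-)_\dl(h).
\]
Hence, adding $|k|^2/(2\dl)$ to \eqref{touch} and taking infima,
\[
(\vp_-)_\dl(h)-16\beta K^2\dl^2\le(\psi_-)_\dl(h-\dl\xi)-\tfrac\dl2|\xi|^2+\Psi(h,s-\dl)+\mu .
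\]
We add these two inequalities and use \eqref{a}, \eqref{b} and \eqref{near}. After division by $\dl^2$,
\[
\frac g2\le20\beta K^2+\frac{2|\xi|^2}{\ep}+2\dl\le\frac g8+\frac g8+2\dl ,
\]
since $|\xi|\le2g/R$ and $R\ge32K$. For small $\dl$ this is a contradiction.
\end{proof}

\section{\bf Decay of the Gap}

Our aim in this section is to show that $F(x,s)/s$ is as small as we please when $\Lm$ is large. We use the tubes
\[
\Nb(x,s)=\{x+t\,p(x,s)+h:\ |t|\le2s,\ |h|\le Ms\},
\]
where $M$ is an absolute constant chosen as follows. By Lemmas \ref{geo} and \ref{hl}, there is an absolute $M_0\ge C_0+2$ such that, for $s/4\le\tau\le s$, only the points $y\pm\tau\,p(y,s)+h$ with $|h|\le M_0s$ matter in $u^\tau(y)$ and $u_\tau(y)$ respectively. If $y\in\Nb(x,s)$, then $|p(y,s)-p(x,2s)|\le C\log M$ and $|p(x,s)-p(x,2s)|\le C$. We take $M$ so large that $C\log M+M_0\le M$. Then
\begin{equation}\label{nest}
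y\in\Nb(x,s),\ |t|\le2s,\ |h|\le M_0s\quad\Longrightarrow\quad y+t\,p(y,s)+h\in\Nb(x,2s).
\end{equation}
In particular $\Nb(x,s)\subseteq\Nb(x,2s)$, so the quantity
\[
\bar E(x,s)=\sup_{\Nb(x,s)}\tfrac12\ell^2
\]
is nondecreasing as $s$ runs through the powers of $2$. We also have
\begin{equation}\label{EE}
E(x,s)-1\le\bar E(x,s)\le E(x,s)+C .
\end{equation}
The upper bound follows from \eqref{mono} and Lemma \ref{geo}. For the lower bound, let $p=p(x,s)$ and note that $s|p|^2-s\le u(x+sp)-u(x)\le s(\bar E(x,s)+|p|^2/2)$.

The first lemma is a quantitative form of the argument of Crandall and Evans \cite{CE}: near a point of almost maximal slope, $u$ is almost affine.

\begin{lem}\label{cal}
Let $\theta\le1/64$ be a power of $2$. If $\bar E(x,s)\le\bar E(x,\theta s)+\theta^2$, then
\[
F(x',\theta s)\le Cs\,\theta^2\log^2(1/\theta)\qquad\mbox{for all }x'\in\Nb(x,\theta s).
\]
\end{lem}

\begin{proof}
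By \eqref{resc} we may take $s=1$. Write $\bar E=\bar E(x,1)$ and $T=1/8$. Since $\Nb(x,1)$ is convex,
\begin{equation}\label{lip}
u(z')-u(z)\le\frac{|z'-z|^2}{2\tau}+\tau\bar E\qquad\mbox{for }z,z'\in\Nb(x,1),\ \tau>0 .
\end{equation}
Pick $y\in\Nb(x,\theta)$ with $\ell(y)^2/2\ge\bar E-2\theta^2$. By Lemmas \ref{conv} and \ref{hl} and by \eqref{nest}, there are points $y^\pm=y\pm Tq_\pm\in\Nb(x,1/4)$, with $q_\pm=p(y,T)+O(1)$, such that
\[
\pm\big(u(y^\pm)-u(y)\big)\ge T\big(|q_\pm|^2/2+\bar E-3\theta^2\big).
\]
Write $q_\pm=q\pm\xi$. Adding the two inequalities,
\begin{equation}\label{line}
u(y^+)-u(y^-)\ge T\big(|q|^2+|\xi|^2+2\bar E-6\theta^2\big).
\end{equation}
Comparing with \eqref{lip} for $\tau=2T$, we find $|\xi|^2\le6\theta^2$.

Let $x'\in\Nb(x,\theta)$. Since $|q-p(x,\theta)|\le C\log(1/\theta)$, we can write $x'=y+tq+h$ with $|t|\le4\theta\le T/2$ and $|h|\le C\theta\log(1/\theta)$. With $j=h-T\xi$,
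\[
x'-y^-=(T+t)q+j,\qquad y^+-x'=(T-t)q-j .
\]
By \eqref{nest}, only points of $\Nb(x,1)$ matter in $u^{T+t}(y^-)$. So \eqref{lip} gives $u^{T+t}(y^-)\le u(y^-)+(T+t)\bar E$, and therefore
\[
\W_\theta u(x')\le\W_{T+t}u(x')\le u(y^-)+(T+t)\bar E+\frac{|(T+t)q+j|^2}{2(T+t)} .
\]
Again by \eqref{lip},
\[
u(x')\ge u(y^+)-(T-t)\bar E-\frac{|(T-t)q-j|^2}{2(T-t)} .
\]
Subtracting and using \eqref{line}, we obtain $F(x',\theta)\le6T\theta^2+2|j|^2/T$, which proves the lemma.
\end{proof}

We come to the main step, in which any bound for the gap is improved by a fixed amount.

\begin{lem}\label{gain}
For each $a\in(0,1]$ there are $c>0$ and $\Lm_0$, depending only on $a$, with the following property. If $u\in\Z(\Lm_0)$, $A\ge a$, and $F(x,s)\le As$ for all $(x,s)$ in the range $\Lm_0$, then $F(o,1)\le A-c$.
\end{lem}

\begin{proof}
(i) \emph{A gain passes to smaller scales.} Let $0<d\le1/2$. We claim that
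\begin{equation}\label{down}
\frac{F(\cdot,2s)}{2s}\le A-d\ \mbox{ on }\Nb(x,2s)\quad\Longrightarrow\quad\frac{F(\cdot,s)}{s}\le A-\frac d{16}\ \mbox{ on }\Nb(x,s).
\end{equation}
Given $y\in\Nb(x,s)$, apply Lemma \ref{hopf} to $u(y+s\,\cdot)/s$ with $s_1=1/2$ and $\kappa=m=0$. By \eqref{nest} the upper end of $Q$ corresponds to a subset of $\Nb(x,2s)$. So we may take $g=2d$, and \eqref{down} follows.

(ii) \emph{Choice of parameters.} Fix $\theta$, depending only on $a$, so small that the bound in Lemma \ref{cal} is at most $a\theta s/2$. For an integer $J\ge1$ put $s_1=\theta^J$. Let $R=C_0J\log(1/\theta)$ and $Q$ be as in Lemma \ref{hopf}, and let $E_0=E(o,1)$.

Let $C_1$ be the constant in Lemma \ref{lag}(ii). By \eqref{mono}, \eqref{EE} and Lemma \ref{geo}, there is $H=C\log R\ge1+C_1$ such that
\begin{equation}\label{top}
E(x,s)+C_1\le E_0+H\quad\mbox{and}\quad\bar E(x,1)\le E_0+H\qquad\mbox{for all }(x,s)\in Q.
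\end{equation}
Here \eqref{mono} is used to bound $E(x,s)$ by $E(x,2)+C$, so that $H$ grows only like $\log J$. We can therefore fix $J$, depending only on $a$, with $102H\le J\theta^2$. Finally put
\[
g=\frac a2\,s_1^5,\qquad\kappa=\frac g{100H}.
\]

(iii) \emph{The lagged gap.} Let $G(x,s)=\W_s(u^\kappa)(x)-u(x)-As$. By Lemma \ref{lag}(ii),
\begin{equation}\label{GG}
G(x,s)\le\big(F(x,s)-As\big)+\kappa\big(E(x,s)+C_1\big).
\end{equation}
Hence $G\le m:=\kappa(E_0+H)$ in $Q$. We claim that $G(x,s_1)\le m-g$ whenever $(x,s_1)\in Q$.

If $E(x,s_1)\le E_0-100H$, then \eqref{GG} gives $G(x,s_1)\le\kappa(E_0-99H)=m-g$. Otherwise \eqref{EE} and \eqref{top} give
\[
\bar E(x,1)-\bar E(x,\theta^J)\le102H\le J\theta^2 .
\]
So $\bar E(x,\theta^j)\le\bar E(x,\theta^{j+1})+\theta^2$ for some $0\le j<J$. By Lemma \ref{cal}, at the scale $s=\theta^{j+1}$ we have $F(\cdot,s)/s\le a/2\le A-a/2$ on $\Nb(x,s)$. We apply \eqref{down} at most $\log_2(1/s_1)$ times, and obtain
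\[
F(x,s_1)\le\Big(A-\frac a2\,s_1^4\Big)s_1=As_1-g .
\]
Now \eqref{GG} and \eqref{top} prove the claim in this case too.

(iv) \emph{Conclusion.} Lemma \ref{hopf} gives
\[
G(o,1)\le m-\frac{100\kappa H}{32}\le\kappa(E_0-2H).
\]
On the other hand, $G(o,1)\ge F(o,1)-A+\kappa(E_0-H)$ by Lemma \ref{lag}(ii). Thus $F(o,1)\le A-\kappa H=A-g/100$. The range used depends only on $\theta$ and $J$.
\end{proof}

\begin{thm}\label{decay}
For each $a\in(0,1]$ and $\Lm'\ge1$ there is $\Lm$, depending only on $a$ and $\Lm'$, such that every $u\in\Z(\Lm)$ satisfies $F(x,s)\le as$ in the range $\Lm'$.
\end{thm}

\begin{proof}
Call $A$ \emph{admissible} if for every $\Lm'$ there is $\Lm$, independent of $X$ and $L$, such that all $u\in\Z(\Lm)$ satisfy $F\le As$ in the range $\Lm'$. By Lemma \ref{lag}(i), $32$ is admissible.

Suppose that $A\ge a$ is admissible. Given $\Lm'$, choose $\Lm\ge2\Lm_0\Lm'$ so that $F\le As$ in the range $2\Lm_0\Lm'$. Then Lemma \ref{gain} applies to the function \eqref{resc} for every $(x_0,s_0)$ in the range $\Lm'$. So $A-c$ is admissible. After at most $1+32/c$ steps we reach an admissible number below $a$.
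\end{proof}

\section{\bf H\"older Estimates for the Gradient}

Theorem \ref{decay} controls $u$ on balls. In this section we first turn this into control along tubes, and then prove the main estimate.

\begin{lem}\label{flat}
There is an absolute constant $\Lm$ such that $\lm(o,1)<1/4$ for every $u\in\Z(\Lm)$.
\end{lem}

\begin{proof}
Let $\nu>0$ be a small absolute constant, and put $p=p(o,1)$. We apply Theorem \ref{decay} to $u$ and $-u$, with $a=\nu^6$, at the scale $s=\nu^{-3}$. By \eqref{sg}, at each point $x=tp$ with $|t|\le2$ there are vectors $q^\pm$ such that
\[
\pm\big(u(x+h)-u(x)-q^\pm\cdot h\big)\le\nu^3\big(1+|h|^2/2\big),\qquad h\in X.
\]
Adding these inequalities for $|h|=1$ gives $|q^+-q^-|\le3\nu^3$. So there are vectors $q(t)$ with
\begin{equation}\label{slice}
u(tp+h)=u(tp)+q(t)\cdot h+O\big(\nu^3(1+|h|^2)\big),\qquad|t|\le2,\ h\in X.
\end{equation}
Write $q=q(0)$. Comparison with \eqref{fit} gives $|q-p|\le C$.

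Let $\rho=\nu^{-2}$, $|h|\le\rho$ and $p'=p(h,2)$. By Lemma \ref{geo}, $|p'-p|\le C\log\rho$ and
\[
p'\cdot p=\tfrac12\big(|p|^2+|p'|^2-|p-p'|^2\big)=|p|^2+O(\log^2\rho).
\]
Hence \eqref{fit} at $(h,2)$ gives $u(tp+h)-u(h)=t|p|^2+O(\log^2\rho)$ for $|t|\le2$. Subtracting the case $h=o$ and using \eqref{slice}, we get
\[
|q(t)-q|\le C\big(\rho^{-1}\log^2\rho+\nu^3\rho\big)\le C\nu .
\]
We use this in \eqref{slice}, and write $tq=tp+t(q-p)$. With $\phi(t)=u(tq)-t|q|^2$, the result is
\begin{equation}\label{tube}
u(tq+h)=\phi(t)+q\cdot(tq+h)+O\big(\nu(1+|h|^2)\big),\qquad|t|\le2,\ h\in X.
\end{equation}

For small $\nu$ and $0\le s\le4$, it follows from \eqref{tube} that
\[
u^s(-2q)=\phi(s-2)+(s/2-2)|q|^2+O(\nu).
\]
By Lemma \ref{conv}, $\phi$ is thus within $C\nu$ of a convex function on $[-2,2]$. Considering $u_s(2q)$, we see that it is also within $C\nu$ of a concave function. So it is within $C\nu$ of its chord, and $\phi(t)=u(o)+\gamma t+O(\nu)$ for some $\gamma\in\R$.

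Let $n=\max(1,|q|)$. Taking $t=1/n$ and $h=-q/n$ in \eqref{tube} gives $|\gamma|\le C\nu n$. The vector $\tilde q=q+\gamma q/n^2$ therefore satisfies $|\tilde q-q|\le C\nu$ and $(\tilde q-q)\cdot q=\gamma+O(\nu)$. Now \eqref{tube} yields
\[
|u(t\tilde q+h)-u(o)-\tilde q\cdot(t\tilde q+h)|\le C\nu(1+|h|^2),\qquad|t|\le1,\ h\in X.
\]
We choose $\nu$ so that $C\nu<1/4$.
\end{proof}

We now state our main result.

\begin{thm}\label{T1}
There are absolute constants $\al\in(0,1/3]$ and $C$ with the following property. Let $X$ be a real Hilbert space, and let $u$ be bounded and infinity-harmonic in $B_1\subseteq X$. Then $u$ is Fr\'echet differentiable in $B_1$, and
\[
\sup_{B_{1/2}}|Du|+\sup_{\substack{x,y\in B_{1/2}\\x\ne y}}\frac{|Du(x)-Du(y)|}{|x-y|^\al}\le C\osc_{B_1}u .
\]
\end{thm}

\begin{proof}
Normalize so that $\osc_{B_1}u\le1/4$. By the definition in Section 2, $u$ is then $1$-Lipschitz in $B_{3/4}$. Extend its restriction to $B_{3/4}$ to a $1$-Lipschitz function on $X$. Taking $p=o$ in \eqref{fit} shows that $\lm(x,s)\le1/4$ for all $x$ and $s$.

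Let $\Lm$ be as in Lemma \ref{flat}, and define $\beta\in(0,1]$ by $(2\Lm)^\beta=2$. Put $d(x)=3/4-|x|$. For $\tau>0$ consider the finite number
\[
\Gamma=\sup_{x\in B_{3/4},\ s>0}\lm(x,s)\Big(\frac{d(x)}{s+\tau}\Big)^\beta .
\]
We claim that $\Gamma\le1$. If not, choose $(x_0,s_0)$ at which the expression exceeds $\Gamma/2$. Since $\lm\le1/4$, we must have $s_0<d(x_0)/(2\Lm)$. Put $\lm_1=4\lm(x_0,s_0)\in(0,1]$. For $|x-x_0|\le\Lm s_0$ and $s\le\Lm s_0$ we have $d(x)\ge d(x_0)/2$, and so
\[
\lm(x,s)\le\Gamma\Big(\frac{2\Lm(s_0+\tau)}{d(x_0)}\Big)^\beta<\lm_1 .
\]
Consider
\[
\tilde u(y)=\frac{u(x_0+\sqrt{\lm_1}\,s_0y)}{\lm_1s_0}.
\]
This function is $L$-Lipschitz with $L=\lm_1^{-1/2}$, and it is infinity-harmonic in $B_{\Lm L}$. Replacing $p$ by $p/\sqrt{\lm_1}$ in \eqref{fit} shows that its flatness is
\[
\tilde\lm(y,s)=\lm(x_0+\sqrt{\lm_1}\,s_0y,\ s_0s)/\lm_1 .
\]
Thus $\tilde u\in\Z(\Lm)$ and $\tilde\lm(o,1)=1/4$, contradicting Lemma \ref{flat}.

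Letting $\tau\to0$, we obtain $\lm(x,s)\le(4s)^\beta$ for $x\in B_{1/2}$. Take $t=0$ and $|h|\le r:=s^{1+\beta/2}$ in \eqref{fit}. We see that on $B_r(x)$ the function $u$ is within $Cs^{1+\beta}=Cr^{1+\al}$ of an affine function, where $\al=\beta/(2+\beta)$. Lemma \ref{camp} gives the estimate. Differentiability in all of $B_1$ follows by rescaling.
\end{proof}

\begin{cor}
Let $X$ be a real Hilbert space.
\begin{enumerate}[(i)]
\item Let $Y\subseteq X$ be closed and non-empty, and let $b:Y\to\R$ be bounded and Lipschitz. Then the absolutely minimizing Lipschitz extension of $b$ belongs to $C^{1,\al}_{loc}(X\setminus Y)$.
\item If $u$ is infinity-harmonic in $X$ and $\liminf_{R\to\infty}R^{-1-\al}\osc_{B_R}u=0$, then $u$ is affine.
\end{enumerate}
\end{cor}

\begin{proof}
(i) By \cite{PSSW}, $b$ has a unique Lipschitz extension $u$ whose Lipschitz constant on each open set $U\subseteq X\setminus Y$ equals that on $\partial U$. Suppose that $u\le c+l|\cdot-x|$, with $l\ge0$, on the boundary of an annulus or punctured ball in $X\setminus Y$ centred at $x$. Let $U$ be the part of this set where the inequality fails. Then $u$ equals the cone on $\partial U$, so it is $l$-Lipschitz on $U$. Moving from a point of $U$ towards $x$ until we meet $\partial U$ gives a contradiction. So $U$ is empty. The same applies to $-u$, and hence $u$ is infinity-harmonic in $X\setminus Y$.

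(ii) Apply Theorem \ref{T1} to $u(R\,\cdot)$, and let $R\to\infty$ along a suitable sequence.
\end{proof}

\section{\bf The Inhomogeneous Equation}

We now return to Problem \eqref{dp}. No sign, monotonicity or smoothness condition on $f$ is needed, because we use only a bound for the right hand side.

\begin{thm}\label{T2}
Let $\al_0=\al/(2+\al)$, with $\al$ as in Theorem \ref{T1}. Let $u$ be bounded and continuous in $B_1\subseteq\R^N$, and suppose that $-\Gamma\le\Df u\le\Gamma$ in the viscosity sense. Then $u$ is differentiable, and
\[
\sup_{B_{1/2}}|Du|+\sup_{\substack{x,y\in B_{1/2}\\x\ne y}}\frac{|Du(x)-Du(y)|}{|x-y|^{\al_0}}\le C\big(\osc_{B_1}u+\Gamma^{1/3}\big),
\]
where $C$ is an absolute constant. In particular, every solution of \eqref{dp} belongs to $C^{1,\al_0}_{loc}(\Om)$.
\end{thm}

\begin{proof}
We may assume that $\osc_{B_1}u\le1$ and $\Gamma\le1$. By \cite[Theorem 2.4]{BM} and its proof, $u$ is Lipschitz near each $x\in B_1$ with constant $2\osc_{B_1}u/(1-|x|)+1+2\Gamma$. So $u$ is $11$-Lipschitz in $B_{3/4}$. Fix $x_0\in B_{1/2}$ and $0<R\le1/48$. On the unit ball $\mathcal B$ of $\R^{N+1}$ define
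\[
U(y,z)=\frac{u(x_0+Ry)-u(x_0)}R+z .
\]
Then $|U|\le12$. By Lemma \ref{lift}, $-R\le\Df U\le R$, and every test function $\phi$ for $U$ has $|D\phi|\ge1$ at the point of contact.

Let $g(t)=t+Rt^2$, so that $1/2\le g'\le3/2$ on $[-12,12]$. If $\phi$ touches $U$ from above, then at the point of contact
\[
\Df g(\phi)=(g')^2\big(g'\,\Df\phi+2R|D\phi|^4\big)>0 .
\]
Thus $U+RU^2$ is a viscosity subsolution of $\Df v=0$. Likewise, $U-RU^2$ is a supersolution. By Jensen's existence theorem and comparison principle \cite{J}, there is a solution $v$ of $\Df v=0$ in $\mathcal B$ with $v=U$ on $\partial\mathcal B$, and it satisfies $|U-v|\le144R$.

Apply Theorem \ref{T1} to $v$ and restrict to $z=0$. For $\rho\le1/2$, it follows that $u$ is within $C(R^2+R\rho^{1+\al})$ of an affine function on $B_{\rho R}(x_0)$. For small $\rho$ take $R=\rho^{1+\al}$. Then the radius is $r=\rho^{2+\al}$ and the error is $Cr^{1+\al_0}$, so Lemma \ref{camp} gives the estimate. The last assertion follows because $f(x,u(x))$ is locally bounded.
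\end{proof}

\section{Appendix}

We prove here Lemma \ref{geo} and two standard lemmas used in Sections 6 and 7.

\begin{proof}[Proof of Lemma \ref{geo}]
First suppose that $s/2\le s'\le s$ and $x'=x+t_0p(x,s)+h_0$, with $|t_0|\le s/2$ and $|h_0|\le s$. We may take $s=1$. Write $p=p(x,1)$ and $p'=p(x',s')$. For $|t|\le1/2$ and $h\in X$ put
\[
y=tp'+h=tp+\big(t(p'-p)+h\big).
\]
Computing $u(x'+y)-u(x')$ by means of \eqref{fit} at $(x',s')$ and at $(x,1)$, we find
\[
|(p-p')\cdot y|\le C\big(1+|h|^2+t^2|p-p'|^2\big).
\]
The choice $t=0$, $|h|=1$ gives $|p-p'|\le C$. The choice $t=1/2$, $h=o$ then gives $|(p-p')\cdot p'|\le C$. Hence $\big||p|^2-|p'|^2\big|\le C$, and the lemma holds in this case.

In general, let $S=C_2\rho^2s$. Repeated doubling of the scale at the centre $x$ shows that $p$ and $E$ change by at most $C\log(C_2\rho)$ between $(x,s)$ and $(x,S)$. If the absolute constant $C_2$ is large, then $x'=x+t\,p(x,S)+h'$ with $|t|\le S/2$ and $|h'|\le S$. So one more step leads to $(x',S)$, and at most $C\log\rho$ further steps lead to $(x',s')$.
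\end{proof}

\begin{lem}\label{camp}
Let $0<\al\le1$ and $0<r_0\le1/4$, and let $u$ be $L$-Lipschitz in $B_{3/4}\subseteq X$. Suppose that for all $x\in B_{1/2}$ and $r\le r_0$, $u$ is within $\Gamma r^{1+\al}$ of an affine function on $B_r(x)$. Then $u$ is Fr\'echet differentiable in $B_{1/2}$, and there
\[
|Du(x)-Du(y)|\le C\big(\Gamma/\al+Lr_0^{-\al}\big)|x-y|^\al .
\]
\end{lem}

\begin{proof}
Let $q(x,r)$ be the gradient of the affine function. Comparing two such functions on the smaller ball gives $|q(x,r)-q(x,r')|\le C\Gamma r^\al$ for $r/2\le r'\le r$. So $q(x,r)$ converges as $r\to0$, and it lies within $C\Gamma r^\al/\al$ of its limit. This limit is $Du(x)$. If $r=2|x-y|\le r_0$, comparison on $B_{r/2}(x)$ gives $|q(x,r)-q(y,r)|\le C\Gamma r^\al$, and the estimate follows. For the remaining pairs we use $|Du|\le L$.
\end{proof}

The proof of the last lemma follows that given in \cite{O} for $\Gamma=0$.

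\begin{lem}\label{lift}
If $-\Gamma\le\Df u\le\Gamma$ in the viscosity sense, then $U(y,z)=u(y)+z$ satisfies the same inequalities. Moreover, every test function $\phi$ for $U$ has $\phi_z=1$ at the point of contact.
\end{lem}

\begin{proof}
Let $\phi$ touch $U$ from above at $(y_0,z_0)$. Restricting to $y=y_0$ gives $\phi_z=1$ and $\phi_{zz}\ge0$ at that point. Put $\xi=D_y\phi(y_0,z_0)$. If $\xi=o$, then $\Df\phi=\phi_{zz}\ge0$. Otherwise let $l(y)=z_0+\xi\cdot(y-y_0)/|\xi|^2$. The function $\psi(y)=\phi(y,l(y))-l(y)$ touches $u$ from above at $y_0$, with $D\psi(y_0)=\xi$. Hence $\Df\phi(y_0,z_0)=\Df\psi(y_0)\ge-\Gamma$. Test functions from below are treated in the same way.
\end{proof}

\end{document}
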